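# A Nash embedding theorem for CR manifolds, and non-rational $C^k$ proper maps between balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $k\ge2$, every compact embeddable strictly pseudoconvex CR manifold of dimension $2n-1$ has a $C^k$ CR embedding into the unit sphere of $\mathbb C^N$ with $N\le C_n(k\log k)^{n-1}$. The exponent $n-1$ is optimal. The embedding can be chosen nowhere $C^{k+1}$. In particular, there are non-rational proper holomorphic maps between balls with any prescribed finite boundary regularity. Thus the regularity required in the reflection principle must grow with the codimension. For maps from $\mathbb B^2$, Forstnerič's regularity hypothesis is optimal up to a logarithmic factor.

## 1. Introduction

Throughout, $n\ge 2$. We address two questions about CR maps into spheres.

**How much regularity forces analyticity?** Baouendi, Huang and Rothschild [BHR, Theorem 5] proved that a CR map from an algebraic hypersurface of finite D'Angelo type in $\mathbb C^n$ to the sphere in $\mathbb C^{n+1}$ is analytic once it has a specified finite number of derivatives. Forstnerič [F2] proved that proper holomorphic maps $\mathbb B^n\to\mathbb B^N$ of class $C^{N-n+1}$ up to the boundary are rational. Mir [Mi] extended the theorem of [BHR] to real-analytic sources and all codimensions, again assuming $C^{N-n+1}$ regularity, and noted that the optimality of this assumption was unknown.

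In low codimension a fixed regularity implies rationality: $C^2$ for $N<2n-1$ (Huang [Hu]), and $C^3$ for $N\le n(n+1)/2$ (Huang–Ji–Xu [HJX]). It has been a long-standing question whether some fixed regularity suffices in all codimensions. The known non-rational maps are continuous [Lø, F1, Do, Ha] or Hölder of exponent less than $1/6$ [St]. To my knowledge, no $C^1$ example was known.

**Do strictly pseudoconvex manifolds embed in spheres?** Forstnerič [F1] and Faran [Fa] showed that $C^\infty$ embeddings do not exist in general. Løw [Lø] and Forstnerič [F1] embedded strictly pseudoconvex domains in balls, continuously up to the boundary. Smooth embeddings are known into infinite-dimensional spheres in the real-analytic case [Le], and into perturbed spheres [HHMS].

From now on, $M$ is a compact connected $C^\infty$ strictly pseudoconvex CR manifold of dimension $2n-1$ that is CR embeddable in some complex Euclidean space. Embeddability is automatic for $n\ge3$, by Boutet de Monvel's theorem.

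**Theorem A.** For every $k\ge2$ there is an integer $N\le C_n(k\log k)^{n-1}$ with the following property. For every such $M$ and every smooth function $\varphi>0$ on $M$, there is a CR map $G:M\to\mathbb C^N$ of class $C^k$ with
$$|G|^2=\varphi .$$
Moreover, $G$ can be chosen not to be $C^{k+1}$ on any nonempty open set.

**Theorem B.** Let $N(n,k)$ be the least $N$ such that every such $M$ has a $C^k$ CR embedding into $S^{2N-1}$. Then for $k\ge 2$,
$$c_nk^{n-1}\le N(n,k)\le C_n(k\log k)^{n-1}.$$
With the same upper bound on $N$, every smoothly bounded strictly pseudoconvex domain $\Omega\Subset\mathbb C^n$ has a proper holomorphic embedding into $\mathbb B^N$ that extends to a $C^k$ embedding of $\overline\Omega$.

**Theorem C.** If $k\ge2$ and $N\ge C_n(k\log k)^{n-1}$, there is a proper holomorphic embedding $\mathbb B^n\to\mathbb B^N$ that is $C^k$ on the closed ball and nowhere $C^{k+1}$ on the sphere. Hence, for large $N$, the least regularity $k(n,N)$ that forces rationality satisfies
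$$c_n\frac{N^{1/(n-1)}}{\log N}\le k(n,N)\le N-n+1 .$$

The last upper bound is Forstnerič's theorem. For $n=2$ the two bounds agree up to a logarithm. I do not know whether the logarithms are necessary, or the order of $k(n,N)$ for $n\ge3$.

**Method.** On the Heisenberg group, a vector of $q^{n-1}$ theta functions has constant length up to an error $e^{-cq}$. We superpose its dilates at frequencies $1,K,K^2,\dots$, reusing finitely many blocks of coordinates. The linearized equation at this superposition is solvable without loss of derivatives, with constants polynomial in $q$. This gives an exact solution (§§3–4), which we transplant to $M$ at a very small scale (§5).

Adding nearly orthogonal oscillations of increasing frequency is an idea of Nash [Na] and Källén [Kä]. Sums of peak functions are used in [Lø, F1]. Our decomposition of products is modelled on Bony's paraproduct. The lower bound in Theorem B is the jet count of [F1].

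## 2. A perturbation lemma

The following is a version of Graves's theorem.

**Lemma 2.1.** Let $X,Y$ be real Banach spaces, $A:X\to Y$ bounded and linear, and $Q:X\times X\to Y$ symmetric and bilinear of norm at most $B$. Suppose that for each $y\in Y$ there is $W\in X$ with
$$\|W\|\le B\|y\|,\qquad\|y-AW\|\le\|y\|/4.$$
If $\|y_0\|\le 1/(20B^3)$, then $AW+Q(W,W)=y_0$ has a solution $W$ for which $A+2Q(W,\cdot)$ is onto.

*Proof.* Start with $W=0$ and repeatedly add an approximate preimage $W'$ of the current error $y$. As long as $\|W\|\le1/(10B^2)$ and $\|y\|\le\|y_0\|$, the new error $y-AW'-2Q(W,W')-Q(W',W')$ has norm at most $(\frac14+\frac15+\frac1{20})\|y\|=\frac12\|y\|$. The norms of the increments therefore sum to at most $2B\|y_0\|\le1/(10B^2)$, and the iteration converges. The same iteration without the term $Q(W',W')$ proves surjectivity. ∎

Our function spaces will consist of uniformly convergent sums of pieces. The norm is always the infimum, over representations, of the supremum of the normalized sizes of the pieces. Such spaces are quotients of $\ell^\infty$-sums of Banach spaces, so they are complete.

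## 3. Tools on the Heisenberg group

Put $d=n-1$ and $\langle a,b\rangle=a\cdot\bar b$. In §§3–4, the constants $C,c>0$ depend only on $n$ unless otherwise indicated.

Let $\mathbb H=\mathbb C^d\times\mathbb R$, with product $(z,t)(z',t')=(z+z',t+t'+\operatorname{Im}z\cdot\bar z')$ and dilations $\delta_r(z,t)=(rz,r^2t)$. Put
$$L_a=\partial_{z_a}+\tfrac i2\bar z_a\partial_t,\qquad w=t+\tfrac i2|z|^2,\qquad \theta_0=dt-\operatorname{Im}(z\cdot d\bar z).$$
The functions $z,w$ are CR, and $[\bar L_a,L_b]=i\delta_{ab}\partial_t$. The function
$$\Phi_0(x,y)=-i(w_x-\bar w_y)-z_x\cdot\bar z_y$$
is left invariant and has real part $|z_x-z_y|^2/2$.

Write $\operatorname{spec}f$ for the support of the Fourier transform of $f$ in $t$. With $Z^I$ denoting words in the real and imaginary parts of the $L_a$, put
$$\|f\|_{r,l}=\max_{|I|\le l}r^{|I|}\|Z^If\|_\infty .$$

### 3.1. A reproducing operator

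Fix $\vartheta\in C_c^\infty(1/8,8)$ equal to $1$ near $[1/4,4]$. Define
$$\kappa(\zeta)=\frac1{2\pi^n}\int\vartheta(\xi)\xi^de^{-\xi\zeta}d\xi,\qquad P_\tau f(x)=\int_{\mathbb H}\tau^n\kappa(\tau\Phi_0(x,y))f(y)\,dy .$$
For $\operatorname{Re}\zeta\ge0$, every derivative of $\kappa$ is $O(e^{-\operatorname{Re}\zeta/8}(1+|\zeta|)^{-l})$ for every $l$. Thus $P_\tau$ is uniformly bounded on $L^\infty$, produces CR functions, and does not enlarge spectra.

**Lemma 3.1.** Let $f$ be smooth with $\operatorname{spec}f\subset[\tau/4,4\tau]$. If $f$ is CR and $O(e^{\tau|z|^2/32})$, then $P_\tau f=f$. If $f$ is bounded, then
$$\|f-P_\tau f\|_\infty\le C\tau^{-1/2}\max_a\|\bar L_af\|_\infty .$$

*Proof.* By invariance, take $\tau=1$ and evaluate at $0$. Let $\gamma_u=(u/\pi)^de^{-u|z|^2}$. For $f=e^{i\xi w}U(z)$ with $\vartheta(\xi)=1$, we have $P_1f(0)=\int U\gamma_\xi$. Since $u\partial_u\gamma_u=\sum_a\partial_{\bar z_a}(\bar z_a\gamma_u)$, integration by parts gives
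$$(f-P_1f)(0)=-\sum_a\int\Gamma_a(z,\xi)\,\bar L_af(z,0)\,dz,\qquad \Gamma_a=\bar z_ae^{\xi|z|^2/2}\int_1^\infty\gamma_{u\xi}\frac{du}u .$$
For $\xi\in\operatorname{supp}\vartheta$, the function $\Gamma_a$ and its $\xi$-derivatives are integrable in $z$ against $e^{|z|^2/20}$. Fourier synthesis in $\xi$ therefore expresses $f-P_1f$ as a sum of convolutions of the $\bar L_af$ with kernels integrable against this weight. Both claims follow. ∎

### 3.2. Norms along Segre varieties

For $\phi$ with compact spectrum and $v\in\mathbb C^d$, put
$$\phi_l(x;v)=\frac{(v\cdot\bar L)^l\phi(x)}{l!},\qquad \phi(x;v)=\sum_{l\ge0}\phi_l(x;v),\qquad \|\phi\|_{(\lambda)}=\sup_{x,v}e^{-\lambda|v|^2/2}|\phi(x;v)| .$$
Finiteness of this norm includes convergence of the series. Let $[\phi]_l=\sup_{x,\,|v|\le1}|\phi_l(x;v)|$. Cauchy's estimates and the triangle inequality give
$$[\phi]_l\le(e\lambda/l)^{l/2}\|\phi\|_{(\lambda)},\qquad \|\phi\|_{(\lambda)}\le\sum_l\Big(\frac l{e\lambda}\Big)^{l/2}[\phi]_l, \tag{3.1}$$
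where the factors for $l=0$ equal $1$. The system $\bar L_1,\dots,\bar L_d,\partial_t$ is elliptic. Hence Bernstein's inequality and interior estimates give
$$\|\phi\|_{\tau^{-1/2},l}\le C_l\|\phi\|_{(\tau)}\quad\text{if }\operatorname{spec}\phi\subset[-4\tau,4\tau]. \tag{3.2}$$

Let $f,f'$ be bounded CR maps with compact spectra, and suppose $\operatorname{spec}f'\subset[0,\lambda]$. Then $f'=F'(z,w)$ with $F'$ entire, and $|F'(z,0)|\le e^{\lambda|z|^2/2}\|f'\|_\infty$ by Phragmén–Lindelöf. Also $\langle f,f'\rangle(0;v)=\langle f(0),F'(\bar v,0)\rangle$. By left invariance,
$$\|\langle f,f'\rangle\|_{(\lambda)}\le\|f\|_\infty\|f'\|_\infty. \tag{3.3}$$

Fix an integer $m\ge2$. Call $\psi$ *polyanalytic* if $\bar L^\alpha\psi=0$ for all $|\alpha|=m$.

**Lemma 3.2 (splitting).** There is $C_1=C_1(n)\ge 1$ such that the following hold whenever $\operatorname{spec}\phi\subset[\tau/4,4\tau]$.

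(a) Suppose $\|\phi\|_{(\lambda)}\le1$ and $4\lambda\le\lambda^*\le\tau/(C_1m)$. Then $\phi=\psi+\phi'$, where $\psi$ is polyanalytic and
$$\|\psi\|_{(1)}\le2m\max(1,\lambda)^{(m-1)/2},\qquad\|\phi'\|_{(\lambda^*)}\le3(\lambda/\lambda^*)^{m/2}.$$

(b) If $\phi$ is bounded and polyanalytic, then $\phi=\sum_{|\alpha|<m}\tau^{-|\alpha|/2}L^\alpha h_\alpha$, with $h_\alpha$ CR and $\|h_\alpha\|_\infty\le C_m\|\phi\|_\infty$.

All these functions have spectrum in $\operatorname{spec}\phi$.

*Proof.* Define
$$R_l\phi=\sum_{|\alpha|=l}\frac1{\alpha!}L^\alpha(i\partial_t)^{-l}P_\tau\bar L^\alpha\phi .$$
The commutation relations show that $(R_l\phi)_l=P_\tau\phi_l$, and that $(R_l\phi)_j=0$ for $j>l$. Put $\phi'=(1-R_0)\cdots(1-R_{m-1})\phi$ and $\psi=\phi-\phi'$. Then $\phi'_l=\phi_l$ for $l\ge m$, so $\psi$ is polyanalytic. Since $\bar L_a\phi_l=\partial_{v_a}\phi_{l+1}$, Lemma 3.1 gives
$$[\phi']_l\le Cm\tau^{-1/2}[\phi']_{l+1}\qquad(l<m).$$
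For $l<m$ and any $\lambda'\le\tau/(C_1m)$, it follows from (3.1) that
$$\Big(\frac l{e\lambda'}\Big)^{l/2}[\phi']_l\le\Big(\frac\lambda{\lambda'}\Big)^{m/2}\Big(\frac{eC^2m\lambda'}\tau\Big)^{(m-l)/2}\le2^{l-m}\Big(\frac\lambda{\lambda'}\Big)^{m/2}.$$
Taking $\lambda'=\lambda^*$ and adding the terms with $l\ge m$ bounds $\phi'$. Taking $\lambda'=\lambda$ gives $(l/e)^{l/2}[\psi]_l\le2\lambda^{l/2}$, which bounds $\psi$.

In (b), ellipticity of $\bar L_1^m,\dots,\bar L_d^m,\partial_t^m$ bounds all scaled derivatives of $\phi$ by multiples of $\|\phi\|_\infty$. The same construction gives $\phi'=0$, and hence the stated representation. ∎

### 3.3. A theta map, and division by it

Associate to $\phi$ the kernel
$$\tilde\phi(x,y)=\phi(x;\bar z_y-\bar z_x)\,e^{-\Phi_0(x,y)}.$$
It is CR in $x$, with spectrum in $1+\operatorname{spec}\phi$. In $y$ it is $e^{-i\bar w_y}$ times an entire function of $\bar z_y$. Moreover,
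$$\|\phi\|_{(\lambda)}=\sup_{x,y} e^{(1-\lambda)|z_x-z_y|^2/2}|\tilde\phi(x,y)|. \tag{3.4}$$
If $f,g$ are CR and $g$ is $e^{iw}$ times a function of $z$, the kernel of $\langle f,g\rangle$ is $\langle f(x),g(y)\rangle$, by the computation preceding (3.3).

**Lemma 3.3.** For every large integer $q$ there is a CR map $g:\mathbb H\to\mathbb C^{q^d}$, equal to $e^{iw}$ times a function of $z$, such that $|g|\le2$ and
$$|\langle g(x),g(y)\rangle-e^{-\Phi_0(x,y)}|\le Ce^{-cq}\quad\text{for }|z_x-z_y|\le\sqrt q/2. \tag{3.5}$$

*Proof.* For $u\in\mathbb R^d$ let
$$\beta_u=(\pi q)^{-d/4}\exp\big(iw-\tfrac12z\cdot z+\sqrt2\,u\cdot z-\tfrac12|u|^2\big).$$
Then $|\beta_u|=(\pi q)^{-d/4}e^{-|u-\sqrt2\operatorname{Re}z|^2/2}$. For $a\in(\mathbb Z/q)^d$ put $g_a=\sum_{j\equiv a}\beta_{j/\sqrt q}$, summing over $j\in\mathbb Z^d$.

Expand $\langle g(x),g(y)\rangle$ as a sum over $j\equiv j'$. The terms with $j-j'=ql\ne0$ contribute at most $Ce^{-q(|l|-1/\sqrt2)^2/4}$. With $\zeta=(z_x+\bar z_y)/\sqrt2$, Poisson summation evaluates the terms with $j=j'$ as
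$$e^{-\Phi_0}(\pi q)^{-d/2}\sum_je^{-(j/\sqrt q-\zeta)\cdot(j/\sqrt q-\zeta)}=e^{-\Phi_0}\sum_{l\in\mathbb Z^d}e^{-\pi^2q|l|^2+2\pi i\sqrt q\,l\cdot\zeta}.$$
Since $|\operatorname{Im}\zeta|\le\sqrt q/2$, this proves (3.5). Taking $x=y$ gives $|g|\le2$. ∎

Formula (3.4), and Cauchy's estimates on a unit polydisc after left translation, give respectively
$$\big\||g|^2-1\big\|_{(2)}\le Ce^{-cq},\qquad|\langle L^\alpha g,L^\beta g\rangle-\alpha!\,\delta_{\alpha\beta}|\le C\alpha!\beta!\,e^{-cq}. \tag{3.6}$$
Put $g_\lambda=g\circ\delta_{\sqrt\lambda}$. Its spectrum is $\{\lambda\}$.

**Lemma 3.4 (division).** Suppose $\tau\ge\lambda/2$, $\lambda+\operatorname{spec}\phi\subset[\tau/4,4\tau]$, and $\|\phi\|_{((1+1/q)\lambda)}\le1$. Then there is a CR map $W$ with spectrum in $\lambda+\operatorname{spec}\phi$ such that
$$\|W\|_\infty\le Cq^d,\qquad\|\phi-\langle W,g_\lambda\rangle\|_{(2\lambda)}\le Ce^{-cq}.$$

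*Proof.* Dilate so that $\lambda=1$. Then $|\tilde\phi(x,y)|\le e^{|z_x-z_y|^2/(2q)}$. Identify $\zeta\in\mathbb C^d$ with $(\zeta,0)\in\mathbb H$. The Fock space reproducing formula reads
$$\tilde\phi(x,y)=\pi^{-d}\int_{\mathbb C^d}\tilde\phi(x,\zeta)e^{-\Phi_0(\zeta,y)}d\zeta .$$
Put $R=\sqrt q/4$ and
$$V(x)=\pi^{-d}\int_{|\zeta-z_x|\le R}\tilde\phi(x,\zeta)g(\zeta)\,d\zeta,\qquad W=P_\tau V.$$
Both maps are $O(q^d)$ and have the required spectrum.

By (3.5) and the Gaussian decay of the omitted integral, $\tilde\phi(x,y)-\langle V(x),g(y)\rangle$ is $O(e^{-cq})$ for $|z_x-z_y|\le R/2$. It is $O(q^de^{|z_x-z_y|^2/(2q)})$ everywhere.

Now apply $P_\tau$ in $x$. It fixes $\tilde\phi$ by Lemma 3.1, and its kernel has Gaussian decay in $z$, uniformly for $\tau\ge1/2$. Hence $\tilde\phi(x,y)-\langle W(x),g(y)\rangle$ is $O(e^{-cq})$ for $|z_x-z_y|\le R/4$ and satisfies the same global bound. Formula (3.4) finishes the proof. ∎

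## 4. An exact solution on the Heisenberg group

Put $\sigma=m-\frac12$ and $s=\sigma/2$, and abbreviate $\|\cdot\|_r=\|\cdot\|_{r,2m}$. Define two spaces.

- $\mathcal X(\mathbb H)$ consists of the sums $\sum_{j\ge0}2^{-\sigma j}f_j$, where $f_j$ is CR, $\operatorname{spec}f_j\subset4^j[\frac13,3]$, and $\sup_j\|f_j\|_\infty<\infty$.
- $\mathcal E(\mathbb H)$ consists of the sums $\sum_{j\ge0}2^{-2\sigma j}E_j$ with $\sup_j\|E_j\|_{2^{-j}}<\infty$.

We use the same notation for vector-valued functions.

**Theorem 4.1.** There is $H\in\mathcal X(\mathbb H)$, with at most $C(m\log m)^d$ components, such that:

1. $|H|^2=1$.
2. Every real $E\in\mathcal E(\mathbb H)$ equals $2\operatorname{Re}\langle W,H\rangle$ for some $W$ with $\|W\|_{\mathcal X}\le C_m\|E\|_{\mathcal E}$.
3. The Gram matrix of $(L^\alpha H)_{|\alpha|<m}$ is uniformly positive definite on $\mathbb H$.

### 4.1. Weighted spaces

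Let $q=\lceil C_0m\log m\rceil$ and $\mu=q^{-2}$. Choose $K\in e^{\mu\mathbb Z}$ with $q^{100n}\le K\le2q^{100n}$, and put $\ell_0=4m\log K$. By taking $C_0=C_0(n)$ large, we make $q$ as large and $\ell_0/q$ as small as needed, uniformly in $m$. In particular, we may assume $Ce^{\ell_0-cq}\le K^{-1}$ for the constants of §3.3.

Define
$$\mathcal G=e^{\mu\mathbb Z}\cap[\tfrac12,\infty),\qquad\Lambda=\{1,K,K^2,\dots\},\qquad S_\tau=[e^{-\mu}\tau,e^\mu\tau],$$
$$\ell(\tau)=\min\{\ell_0,\ \mu^{-1}\operatorname{dist}(\log\tau,\log\Lambda)\},\qquad b(\tau)=\tau^{-s}e^{-\ell(\tau)}.$$
Then $b\le1$ on $\mathcal G$, and $b(\lambda)=\lambda^{-s}$ on $\Lambda$. Multiplying $\tau$ by $1+O(\mu)$ changes $b(\tau)$ by a bounded factor.

Let $X$ consist of the sums $\sum_{\tau\in\mathcal G}f_\tau$ of CR maps with $\operatorname{spec}f_\tau\subset S_\tau$, normed using $\sup_\tau\|f_\tau\|_\infty/b(\tau)$. Grouping frequencies shows that $X\subset\mathcal X(\mathbb H)$ continuously.

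Call $(\tau,\lambda)\in\mathcal G\times\Lambda$ *admissible* if $\lambda=1$ or $K^{-3}\tau\le\lambda\le2\tau$. Each $\tau$ belongs to at most five admissible pairs. For an admissible pair, a *$(\tau,\lambda)$-atom* is a function $\phi$ with
$$\lambda+\operatorname{spec}\phi\subset S_\tau,\qquad\|\phi\|_{((1+1/q)\lambda)}\le b(\tau)b(\lambda).$$
Let $Y$ consist of the functions $\operatorname{Re}\sum a_{\tau,\lambda}\phi_{\tau,\lambda}$, with one atom for each admissible pair, normed using $\sup|a_{\tau,\lambda}|$.

Atoms can be divided using Lemma 3.4. We next show that products and division errors can be expanded in atoms.

For $\tau,\tau'\in\mathcal G$, say that $\phi$ has *type $(\tau,\tau')$* if $\operatorname{spec}\phi\subset\tau-\tau'+[-3\mu\tau,3\mu\tau]$ and one of the following holds:

(i) $\tau'\le\tau$ and $\|\phi\|_{(e^\mu\tau')}\le b(\tau)b(\tau')$;

(ii) $\tau'\le2\tau$ and $\|\phi\|_{(2\tau')}\le e^{-\ell_0}b(\tau)b(\tau')$.

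**Lemma 4.2.** The real part of a sum containing at most one function of each type has $Y$-norm at most $Cq^6$. If all the types that occur satisfy
$$\tau'\ge K/2,\qquad\tau\ge K^3\tau', \tag{4.1}$$
then its norm is at most $Cq^6K^{-1/4}$.

*Proof.* If $\lambda+\operatorname{spec}\phi$ lies in an interval $\tau^*(1+O(\mu))$, smooth multipliers in $t$ split $\phi$ into $O(1)$ pieces, each with shifted spectrum in a single window $S_{\tau}$. Their kernels have bounded $L^1$ norms, so the norms $\|\cdot\|_{(\lambda)}$ increase by at most a constant. We apply this in each of three cases to a function $\phi$ of type $(\tau,\tau')$.

*Case 1: $\tau\ge K^{5/2}\tau'$.* Choose $\lambda\in\Lambda$ with $K^{-2}\tau<\lambda\le K^{-1}\tau$, and apply Lemma 3.2(a) with $\lambda^*=\lambda$. Since $\frac{m-1}2=s-\frac14$ and $\frac m2=s+\frac14$, we obtain $\phi=\psi+\phi'$ with
$$\|\psi\|_{(1)}\le Cm\,\tau'^{-1/4}b(\tau),\qquad\|\phi'\|_{(\lambda)}\le C(K^2\tau'/\tau)^{1/4}b(\tau)b(\lambda).$$
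Under (ii), the extra factor $2^{m/2}$ is absorbed by $e^{-\ell_0}$. Both $1+\operatorname{spec}\psi$ and $\lambda+\operatorname{spec}\phi'$ lie in $\tau(1+O(\mu))$. So $\phi$ is a combination of $O(1)$ atoms with coefficients at most
$$Cm\big(\tau'^{-1/4}+(K^2\tau'/\tau)^{1/4}\big). \tag{4.2}$$

*Case 2: $\tau<K^{5/2}\tau'$, (i) holds, and $\ell(\tau')<\ell_0$.* Choose $\lambda\in\Lambda$ with $|\log(\lambda/\tau')|=\mu\ell(\tau')$. Then $e^\mu\tau'\le(1+1/q)\lambda$.

Put $\tau^*=\tau-\tau'+\lambda\ge\lambda$. The ratio $\tau^*/\tau$ lies between $1$ and $\lambda/\tau'$, so $\ell(\tau^*)\le\ell(\tau)+\ell(\tau')$. Since $s\mu\ell_0\le1$, we get
$$b(\tau)b(\tau')\le Cb(\tau^*)b(\lambda).$$
Also $\lambda+\operatorname{spec}\phi\subset\tau^*(1+O(\mu))$. Thus $\phi$ is a combination of $O(1)$ atoms with bounded coefficients.

*Case 3: all remaining cases.* Here $\tau<K^{5/2}\tau'$ and $\|\phi\|_{(2\tau')}\le e^{-\ell_0}(\tau\tau')^{-s}$. Choose $\lambda\in\Lambda$ with $K\tau\le\lambda<K^2\tau$. Then $\lambda+\operatorname{spec}\phi\subset\lambda(1+O(\mu))$ and
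$$\|\phi\|_{(\lambda)}\le K^{-4m+13s/2}\lambda^{-2s}\le b(\lambda)^2 .$$
The conclusion of Case 2 holds again.

For fixed $\tau$, the sum of the coefficients over $\tau'$ is at most $C\mu^{-1}(m+\log K)\le Cq^3$. Under (4.1), it is at most $Cq^3K^{-1/4}$, by (4.2). Each resulting atom has first index within a factor $2K^2$ of $\tau$. Hence at most $Cq^3$ values of $\tau$ contribute to any given admissible pair. ∎

By (3.3) and Lemma 4.2, the form $Q(f,f')=\operatorname{Re}\langle f,f'\rangle$ maps $X\times X$ to $Y$ with norm at most $Cq^6$.

**Lemma 4.3.** The real functions in $\mathcal E(\mathbb H)$ embed continuously in $Y$.

*Proof.* In this proof constants may depend on $m$. Choose a real function $\omega=\omega_1(z,\bar z)\omega_2(t)$ of integral one whose other moments of weighted degree less than $2m$ vanish. We can take $\omega_1$ to be a polynomial times $e^{-|z|^2}$, and $\hat\omega_2\in C_c^\infty$. Then
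$$\omega(y;v)=\omega_1(z,\bar z+v)\,\omega_2(t-\tfrac i2z\cdot v)$$
has $L^1$ norm at most $Ce^{C|v|^2}$ against any fixed polynomial weight.

Let $\mathcal M_rE(x)=\int E(x\,\delta_ry^{-1})\omega(y)\,dy$. Its spectrum lies in $[-C/r^2,C/r^2]$. The kernel of $\mathcal M_r-\mathcal M_{r\sqrt K}$ annihilates polynomials of weighted degree less than $2m$, and so do all its $\bar L$-derivatives. Taylor's inequality on $\mathbb H$ [FS, Chapter 1] gives
$$\|(\mathcal M_r-\mathcal M_{r\sqrt K})E\|_{(C/r^2)}\le C\|E\|_{\mathcal E}\sum_j2^{-2\sigma j}\min\{1,(2^jr)^{2m}\}\le Cr^{2\sigma}\|E\|_{\mathcal E}.$$
Take $r_j=C'K^{-j/2}$ with $C'$ large, and write
$$E=\mathcal M_{r_0}E+\sum_{j\ge1}(\mathcal M_{r_j}-\mathcal M_{r_{j-1}})E.$$
For each $j\ge0$, the $j$-th term is $O(\|E\|_{\mathcal E})$ times a $(K^j,K^j)$-atom. ∎

### 4.2. Proof of Theorem 4.1

Use seven mutually orthogonal copies of $\mathbb C^{q^d}$, numbered $0,\dots,6$. Place $g_1$ in block $0$. For $j\ge1$, place $g_{K^j}$ in the block among $1,\dots,6$ congruent to $j$ modulo $6$. Put
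$$H^*=\sum_{\lambda\in\Lambda}\lambda^{-s}g_\lambda\in X,\qquad AW=2Q(W,H^*).$$

*An approximate inverse of $A$.* Given a $(\tau,\lambda)$-atom $\phi$, Lemma 3.4 provides $W_{\tau,\lambda}$, valued in the block of $g_\lambda$, with spectrum in $S_\tau$ and size at most $Cq^db(\tau)$. The error $\phi-2\langle W_{\tau,\lambda},\lambda^{-s}g_\lambda\rangle$ is $K^{-1}$ times a function of type $(\tau,\lambda)$, in the sense of (ii).

The other terms of $AW_{\tau,\lambda}$ come from the other $g_{\lambda'}$ in the same block. There are none if $\lambda=1$. If $\lambda>1$, then $\tau,\lambda'\ge K/2$, and either $\lambda'\ge K^6\lambda\ge K^3\tau$ or $\lambda'\le K^{-6}\lambda\le K^{-3}\tau$. After conjugation if necessary, these terms are $O(q^d)$ times functions whose types satisfy (4.1).

Summing over atoms, each type occurs a bounded number of times. So for every $y\in Y$ there is $W\in X$ with
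$$\|W\|_X\le Cq^d\|y\|_Y,\qquad\|y-AW\|_Y\le Cq^{d+6}K^{-1/4}\|y\|_Y .$$

*The initial error.* Put $c_0=1+\sum_{\lambda\in\Lambda}\lambda^{-2s}$ and $y_0=c_0-|g|^2-|H^*|^2$. By (3.6), the diagonal terms $\lambda^{-2s}(1-|g_\lambda|^2)$ are $K^{-1}$ times functions of type $(\lambda,\lambda)$. The cross terms have types satisfying (4.1). Thus $\|y_0\|_Y\le Cq^6K^{-1/4}$.

*Conclusion.* Since $K^{1/4}\ge q^{25d+25}$, Lemma 2.1 applies with $B=q^{d+7}$. Let $W$ be the resulting solution, and set
$$H=c_0^{-1/2}(H^*+W,\ g).$$
This map has $8q^d$ components and satisfies (1). Property (2) follows from surjectivity in Lemma 2.1, the open mapping theorem and Lemma 4.3. Property (3) follows by applying (3.6) to the last block, since $C(m+1)^d(m!)^2e^{-cq}<\frac12$. ∎

## 5. Proof of Theorem A

Take $m=2k+1$, so that $\sigma=2k+\frac12$.

We use four parameters, chosen in this order: a large integer $J$, then small numbers $\eta$, $\varepsilon$, $\rho$. Constants $C$ may now depend on $M,\varphi,k$, but not on these four parameters. The symbol $o(1)$ denotes a quantity that, for fixed $J$ and $\eta$, becomes arbitrarily small when $\varepsilon$ is small and $\rho$ is then sufficiently small. It is always uniform in the scale index $j$ below.

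### 5.1. Peak functions and charts

Fix a contact form $\theta$ with $-i\,d\theta(L,\bar L)>0$ on nonzero $(1,0)$ vectors. Fix finitely many real fields $Z_i$ spanning $\ker\theta$, and use them to define $\|\cdot\|_{r,l}$ and $\|\cdot\|_r$ on $M$.

Let $D(x,y)$ be the Carnot–Carathéodory distance. Small balls of radius $r$ have volume comparable to $r^{2n}$ [NSW]. Integration along horizontal curves gives Taylor's inequality: if $Z^I\phi(p)=0$ for all $|I|<l$, then for such $I$,
$$|Z^I\phi(x)|\le C\,D(x,p)^{l-|I|}\max_{|I'|=l}\ \sup_{D(y,p)\le2D(x,p)}|Z^{I'}\phi(y)|. \tag{5.1}$$

**Lemma 5.1.** There is a smooth function $\Phi_p(x)$ on $M\times M$, CR in $x$, such that $\operatorname{Re}\Phi_p\ge0$ and $|\Phi_p(x)|\asymp D(x,p)^2$. At $x=p$ it satisfies $d\Phi_p=-i\theta$, and $LL'\Phi_p=0$ for all $(1,0)$ fields $L,L'$.

*Proof.* Locally, $M$ projects onto a strictly pseudoconvex hypersurface in $\mathbb C^n$. Take normalized Levi polynomials and patch them by a partition of unity in $p$. This gives functions $\Phi'_p$, CR near $p$ and vanishing at $p$, with the stated derivatives and with $\operatorname{Re}\Phi'_p\ge c|x-p|^2$ near $p$.

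Embeddability implies that $\bar\partial_b$ has closed range [Ko]. The Szegő projection $\Pi$ then satisfies $I-\Pi=\mathcal N\bar\partial_b$, where $\mathcal N$ is continuous on smooth forms and on distributions [Hs, Part I, Theorem 1.2].

Let $\chi_p(x)$ be a cutoff supported near the diagonal and equal to one on a smaller neighbourhood of it. The integrable function $\chi_p/\Phi_p'$ has distributional $\bar\partial_b$ equal to the smooth form $\bar\partial_b\chi_p/\Phi'_p$, as one sees by replacing $\Phi_p'$ with $\Phi_p'+\delta$ and letting $\delta\downarrow0$. Hence $u_p=(I-\Pi)(\chi_p/\Phi_p')$ is jointly smooth in $(x,p)$. For large $C$, put
$$\Phi_p=(\chi_p/\Phi'_p-u_p+C)^{-1}.$$
This is CR and has positive real part away from $p$. Near $p$ it equals $\Phi_p'/(1+(C-u_p)\Phi_p')$. The comparison with $D^2$ is the ball-box theorem [NSW]. ∎

In particular, $Z_i\Phi_p=O(D(\cdot,p))$. Hence, for all $i,I,l$ and $0<r\le1$,
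$$r^{|I|}\big|Z^I[\kappa^{(i)}(\Phi_p/r^2)]\big|\le C_{i,I,l}(1+D(\cdot,p)/r)^{-l}. \tag{5.2}$$
For horizontal fields $Z,Z'$, Lemma 5.1 also gives
$$ZZ'\Phi_p(p)=i\,d\theta(Z^{0,1},Z'^{1,0}). \tag{5.3}$$
The function $\Phi_0$ satisfies the same identity on $\mathbb H$.

By Darboux's theorem and a linear symplectic change of variables, each point has a chart into $\mathbb H$ that pulls $\theta_0$ back to $\theta$ and matches the complex structures at that point. Shrink the charts until the complex structures differ by at most $\varepsilon$. Since $\dim M=2n-1$, this cover has a finite refinement consisting of $2n$ families of disjoint open sets. Translate the images in each family so that they are disjoint. We obtain open sets $U_1,\dots,U_{2n}$ covering $M$ and embeddings $\Psi_\nu:U_\nu\to\mathbb H$.

Choose real $\chi_\nu\in C_c^\infty(U_\nu)$ with $\sum\chi_\nu^2=1$. By (5.3), for nearby points in a compact subset of $U_\nu$,
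$$|\Phi_p(x)-\Phi_0(\Psi_\nu x,\Psi_\nu p)|\le C\varepsilon D(x,p)^2+C_\varepsilon D(x,p)^3. \tag{5.4}$$
Give $M$ the contact volume that these charts identify with Lebesgue measure.

### 5.2. Transferring CR functions

Let $r_j=2^{-j}\rho$, and choose a maximal $r_j$-separated set $\mathcal P_j\subset M$. A *packet* at $(j,p)$ is a CR function $h$ whose horizontal derivatives through order $2m$ are continuous and satisfy
$$r_j^{|I|}|Z^Ih|\le(1+D(\cdot,p)/r_j)^{-2n-m-1}.$$
Define two spaces on $M$.

- $\mathcal X$ consists of the sums $\sum_{j\ge0}2^{-\sigma j}f_j$, where $f_j=\sum_{p\in\mathcal P_j}a_{j,p}h_{j,p}$ and the $h_{j,p}$ are packets. It is normed using $\sup|a_{j,p}|$.
- $\mathcal E$ consists of the sums $\sum_{j\ge0}2^{-2\sigma j}E_j$. It is normed using $\sup\|E_j\|_{r_j}$.

The volume estimate gives
$$\sum_{p\in\mathcal P_j}(1+D(x,p)/r_j)^{-2n-1}\le C. \tag{5.5}$$
So $\|f_j\|_{r_j}\le C\sup_p|a_{j,p}|$. Every vector field is a combination of horizontal words of length at most two, and $\sigma>2k$. Therefore $\mathcal X\subset C^k(M)$.

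For $f$ on $\mathbb H$, put $f^\nu=f\circ\delta_{1/\rho}\circ\Psi_\nu$. Let $\chi\in C_c^\infty(U_\nu)$ be independent of $\rho$, with $|\chi|\le C$. For small $\rho$ we have
$$\|\chi f^\nu\|_{r_j,l}\le C_l\|f\|_{2^{-j},l},$$
and the analogous estimate holds in the other direction. Indeed, $d\Psi_\nu$ is uniformly bounded above and below on $\ker\theta$, and each derivative of a cutoff or chart coefficient carries an extra factor $r_j$.

Define the CR function
$$T_j^\chi f(x)=\int_Mr_j^{-2n}\kappa(\Phi_y(x)/r_j^2)\,\chi(y)f^\nu(y)\,dy .$$
Partition $M$ according to the nearest point of $\mathcal P_j$. By (5.2), this writes $T_j^\chi f$ as a sum of packets with coefficients $O(\|f\|_\infty)$.

**Lemma 5.2.** If $f$ is CR, $\|f\|_\infty\le1$ and $\operatorname{spec}f\subset4^j[\frac14,4]$, then $\|T_j^\chi f-\chi f^\nu\|_{r_j,l}=o(1)$ for each fixed $l$, uniformly in $f$.

*Proof.* Compare the integral with the reproducing formula of Lemma 3.1. In both integrals, points at distance more than $Rr_j$ from $x$ contribute $O(1/R)$. On the remaining ball, (5.4) bounds the difference of the arguments of $\kappa$ by $C\varepsilon R^2+C_\varepsilon R^3\rho$, and the oscillation of $\chi$ tends to zero with $\rho$. Since $R$ is arbitrary, the case $l=0$ follows.

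Both functions have uniformly bounded scaled derivatives of each order. The general case follows by induction from Landau's inequality $\|Z_iu\|_\infty^2\le4\|u\|_\infty\|Z_i^2u\|_\infty$. ∎

For $f=\sum2^{-\sigma j}f_j\in\mathcal X(\mathbb H)$, fix a representation within a factor two of the norm, and put
$$T_\nu f=\sum_j2^{-\sigma j}T_j^{\chi_\nu}f_j.$$
Then $\|T_\nu f\|_{\mathcal X}\le C\|f\|_{\mathcal X(\mathbb H)}$.

### 5.3. A first approximation that generates all jets

Let $H'=\sum_j2^{-(2m+1/2)j}H'_j$ be given by Theorem 4.1 with $2m+1$ in place of $m$. Put $\chi'_\nu=\chi_\nu\sqrt{\varphi-\eta^2}$ and define the smooth CR map
$$F=\Big(\sum_{j\le1/\varepsilon}2^{-(2m+1/2)j}T_j^{\chi'_\nu}H_j'\Big)_{\nu=1}^{2n}.$$
By Lemma 5.2, its $\nu$-th block differs from $\chi_\nu'(H')^\nu$ by $o(1)$ in the norm $\|\cdot\|_\rho$. Hence
$$\|F\|_\rho\le C,\qquad\big\||F|^2-(\varphi-\eta^2)\big\|_\rho=o(1). \tag{5.6}$$

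At every point $p$, some $\chi_\nu(p)^2\ge1/(2n)$. Let $L_1,\dots,L_d$ be a local orthonormal $(1,0)$ frame on $M$, taken from a fixed finite atlas. At $p$, it is within $O(\varepsilon)$ of a unitary rotation of the pulled-back Heisenberg frame. Theorem 4.1(3) therefore implies:

$(*)$ The vectors $\rho^{|\alpha|}L^\alpha F(p)$, $|\alpha|<2m$, have a uniformly positive definite Gram matrix.

**Lemma 5.3.** Let $l\le2m$, $p\in M$ and $\phi\in C^l(M)$. There is a smooth CR map $V$, depending linearly on the jet of $\phi$ at $p$, such that
$$Z^I(\phi-\langle V,F\rangle)(p)=0\quad(|I|<l),\qquad\|V\|_\rho\le C\max_{|I|<l}\rho^{|I|}|Z^I\phi(p)| .$$

*Proof.* Choose ambient complex affine functions $z_a$ vanishing at $p$, with $L_az_b(p)=\delta_{ab}$. Put $\zeta_a=z_a/\rho$ for $1\le a\le d$, and $\zeta_0=\Phi_p/\rho^2$.

The jets in question are represented by polynomials in $\zeta_0,\zeta_1,\dots,\zeta_d,\bar\zeta_1,\dots,\bar\zeta_d$ of weight less than $l$, where $\zeta_0$ has weight two. The correspondence between Taylor coefficients and horizontal derivatives is triangular by weight. So the size of the coefficients is comparable to $\max_{|I|<l}\rho^{|I|}|Z^I\phi(p)|$, uniformly for $\rho\le1$. In the same way, the coefficients of the pure monomials $\bar\zeta^\alpha$ correspond to the numbers $\rho^{|\alpha|}\bar L^\alpha\phi(p)$.

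By $(*)$, there is a constant vector $v$ of controlled size such that $\langle v,F\rangle$ has the same pure coefficients as $\phi$. The jet of the difference has the form $\sum_{a=0}^d\zeta_a\phi^a$, with controlled jets $\phi^a$. Repeat the argument with each $\phi^a$. After $l$ rounds we obtain a solution that is a polynomial in $\zeta$ of degree less than $l$, with controlled coefficients.

To make it globally bounded, apply this construction to $(1+\zeta_0)^l\phi$ and divide the result by $(1+\zeta_0)^l$. The required estimate holds because $|1+\zeta_0|\asymp(1+D(\cdot,p)/\rho)^2$ dominates each $\zeta_a$ and its $\rho$-scaled derivatives. ∎

### 5.4. Products

Let $\mathcal Y$ be the space of real functions $y=E+\operatorname{Re}\langle u,F\rangle$, with $E\in\mathcal E$ and $u\in\mathcal X$, normed by
$$\|y\|_{\mathcal Y}=\inf\big(\|E\|_{\mathcal E}+\eta\|u\|_{\mathcal X}\big).$$
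In a product $\sum_{i,j}2^{-\sigma(i+j)}\operatorname{Re}\langle f_j,f_i'\rangle$, call the terms with $|i-j|\le J$ the *near part*, and the other terms the *far part*.

**Lemma 5.4.** If $f,f'\in\mathcal X$ are represented with coefficients at most one, the far part of $\operatorname{Re}\langle f,f'\rangle$ has $\mathcal Y$-norm at most $C(2^{-J/2}+\eta)$. Moreover,
$$\|\operatorname{Re}\langle f,f'\rangle\|_{\mathcal Y}\le C\|f\|_{\mathcal X}\|f'\|_{\mathcal X}.$$

*Proof.* It suffices to treat scalar functions and the terms with $i<j-J$. Fix $j>J$ and put $\phi=\sum_{i<j-J}2^{-\sigma i}\bar f_i'$. Since $\sigma=m-\frac12$, summing geometric series gives
$$\rho^{|I|}|Z^I\phi|\le C\quad(|I|<m),\qquad r_j^{|I|}|Z^I\phi|\le C2^{-\sigma j-J/2}\quad(m\le|I|\le2m).$$
For $p\in\mathcal P_j$, Lemma 5.3 with $l=m$ gives $V_p$ with $\|V_p\|_\rho\le C$. Since $j>J$, the function $\langle V_p,F\rangle$ also satisfies the second estimate. By (5.1), the remainder $\Delta_p=\phi-\langle V_p,F\rangle$ satisfies
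$$r_j^{|I|}|Z^I\Delta_p|\le C2^{-\sigma j-J/2}(1+D(\cdot,p)/r_j)^m\qquad(|I|\le2m).$$
Now
$$h_{j,p}\phi=\langle h_{j,p}V_p,F\rangle+h_{j,p}\Delta_p,$$
and the components of $h_{j,p}V_p$ are bounded multiples of packets. Multiply by $2^{-\sigma j}a_{j,p}$ and sum, using (5.5). This proves the first claim.

The argument also applies with $J=0$. The near part is then the diagonal sum, which is bounded in $\mathcal E$. This proves the second claim. ∎

The next lemma transfers quadratic identities from $\mathbb H$ to $M$.

**Lemma 5.5.** Suppose that $f,f'\in\mathcal X(\mathbb H)$ and $E=\operatorname{Re}\langle f,f'\rangle\in\mathcal E(\mathbb H)$, and that all three have norm at most one. Then
$$\big\|\operatorname{Re}\langle T_\nu f,T_\nu f'\rangle-\chi_\nu^2E^\nu\big\|_{\mathcal Y}\le C2^{-J/2}+C2^{\sigma J}\eta+o(1).$$

*Proof.* Let $E_*$ be the near part of the product on $\mathbb H$. Its $\mathcal E(\mathbb H)$-norm is at most $C2^{\sigma J}$. By Lemma 5.2, the near part on $M$ equals $\chi_\nu^2E_*^\nu+o(1)$ in $\mathcal E$. Lemma 5.4 bounds the far part on $M$. It remains to bound $\chi_\nu^2(E-E_*)^\nu$ in $\mathcal Y$.

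*Step 1: the far part on $\mathbb H$.* For $j-i>J$, apply Lemma 3.2(a) to $\langle f_j,f'_i\rangle$ and $\langle f'_j,f_i\rangle$, with $\tau=4^j$, $\lambda=3\cdot4^i$ and $\lambda^*=4^j/(C_1m)$. By (3.2), the remainders have $\|\cdot\|_{2^{-j}}$-norm at most $C2^{-m(j-i)}$. Summing gives
$$E-E_*=\operatorname{Re}\psi+E',\qquad\|E'\|_{\mathcal E(\mathbb H)}\le C2^{-J/2},$$
where $\psi$ is bounded and polyanalytic, with spectrum in $[4^J,\infty)$. This identity also shows that $\|\operatorname{Re}\psi\|_{\mathcal E(\mathbb H)}\le C2^{\sigma J}$.

Apply to $2\operatorname{Re}\psi$ a smooth dilation-invariant partition of unity in the positive $t$-frequencies, subordinate to the intervals $4^j(\frac13,3)$. Its multipliers annihilate $\bar\psi$. Since $2m$ horizontal derivatives control $m$ derivatives in $t$, the $j$-th piece of $\psi$ has supremum at most
$$C2^{\sigma J}\sum_i2^{-2\sigma i}\min(1,2^{2m(i-j)})\le C2^{\sigma J}2^{-2\sigma j}.$$
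Each piece is polyanalytic. Lemma 3.2(b) gives
$$\psi=2^{\sigma J}\sum_{j\ge J}2^{-2\sigma j}\sum_{|\alpha|<m}2^{-j|\alpha|}L^\alpha h_{j,\alpha}, \tag{5.7}$$
where $h_{j,\alpha}$ is CR, $\|h_{j,\alpha}\|_\infty\le C$, and $\operatorname{spec}h_{j,\alpha}\subset4^j[\frac13,3]$.

*Step 2: transferring a term of (5.7).* Write $h=h_{j,\alpha}$. Let $\tilde L_a$ be the pullback of the Heisenberg field $L_a$ by $\Psi_\nu$, cut off outside a neighbourhood of $\operatorname{supp}\chi_\nu$. Lemma 5.2 with $l=3m$ gives
$$\chi_\nu^2(2^{-j|\alpha|}L^\alpha h)^\nu=r_j^{|\alpha|}\tilde L^\alpha T_j^{\chi_\nu^2}h+o(1)\quad\text{in }\|\cdot\|_{r_j}.$$
By the chain rule,
$$r_j^{|\alpha|}\tilde L^\alpha[\kappa(\Phi_y/r_j^2)]=\sum_{i\le|\alpha|}2^{j(2i-|\alpha|)}\kappa^{(i)}(\Phi_y/r_j^2)\,\phi_{i,y}.$$
Here $\phi_{i,y}$ is a sum of products of $i$ factors $\rho^{|\beta|-2}\tilde L^\beta\Phi_y$ with $|\beta|\ge1$. Its $\rho$-scaled derivatives through order $2m$ are $O((1+D(\cdot,y)/\rho)^m)$.

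Apply Lemma 5.3 to $\phi_{i,y}$, with $l=2m$, at the point $p\in\mathcal P_j$ nearest to $y$. We get $\phi_{i,y}=\langle V,F\rangle+\Delta$, where $\|V\|_\rho\le C$ and, by (5.1),
$$r_j^{|I|}|Z^I\Delta|\le C2^{-2mj}(1+D(\cdot,p)/r_j)^{3m}\qquad(|I|\le2m).$$
The factors $\kappa^{(i)}(\Phi_y/r_j^2)$ are CR and decay as in (5.2), and $2i-|\alpha|\le m-1$. Integration in $y$ therefore gives
$$r_j^{|\alpha|}\tilde L^\alpha T_j^{\chi_\nu^2}h=2^{j(m-1)}\langle u_j,F\rangle+2^{-j(m+1)}E_j,$$
where $u_j$ is a sum of packets at level $j$ with bounded coefficients, and $\|E_j\|_{r_j}\le C$.

Insert this in (5.7). Since $m-1<\sigma$, the terms $u_j$ sum to a map of $\mathcal X$-norm at most $C2^{\sigma J}$. The terms $E_j$ sum to a function of $\mathcal E$-norm at most $C2^{\sigma J-(m+1)J}\le C2^{-J}$. Thus
$$\|\chi_\nu^2\operatorname{Re}\psi^\nu\|_{\mathcal Y}\le C2^{-J}+C2^{\sigma J}\eta+o(1),$$
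which completes the proof. ∎

### 5.5. Solving the equation

Let $H$ be given by Theorem 4.1 for $m$, and put $G^*=(T_\nu H)_{\nu=1}^{2n}$. For pairs of maps with components in $\mathcal X$, define
$$A(u,W)=2\eta^{-1}\operatorname{Re}\langle u,F\rangle+2\operatorname{Re}\langle W,G^*\rangle .$$
Let $Q$ be the symmetric bilinear form associated with $|u|^2+|W|^2$. By Lemma 5.4, both are bounded with values in $\mathcal Y$, and $\|Q\|\le C$.

Given $y\in\mathcal Y$, choose a representation $y=E+\operatorname{Re}\langle u_0,F\rangle$ within a factor two of its norm. Cutting off in the charts gives real functions $E_\nu\in\mathcal E(\mathbb H)$, of norm at most $C\|E\|_{\mathcal E}$, with $(E_\nu)^\nu=E$ on $\operatorname{supp}\chi_\nu$. Use Theorem 4.1(2) to solve $2\operatorname{Re}\langle W_\nu,H\rangle=E_\nu$, and put
$$u=\eta u_0/2,\qquad W=(T_\nu W_\nu)_\nu .$$
Then $\|(u,W)\|_{\mathcal X}\le C\|y\|_{\mathcal Y}$. Apply Lemma 5.5 to the pairs $(W_\nu,H)$ and $(H,H)$, and use $\sum\chi_\nu^2=1$. We obtain
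$$\|y-A(u,W)\|_{\mathcal Y}\le\delta\|y\|_{\mathcal Y},\qquad\big\||G^*|^2-1\big\|_{\mathcal Y}\le\delta,$$
where $\delta=C2^{-J/2}+C2^{\sigma J}\eta+o(1)$.

So the constant $B$ in Lemma 2.1 can be taken independent of all four parameters. Choose $J,\eta,\varepsilon,\rho$, in that order, so that $\delta\le\frac14$ and
$$y_1=\eta^{-2}(\varphi-|F|^2)-|G^*|^2$$
has $\mathcal Y$-norm at most $1/(40B^3)$. This is possible by (5.6).

Next, $\mathcal X$ contains a function that is nowhere $C^{k+1}$. Indeed, fix a closed coordinate ball $\overline U$. For $p\in\mathcal P_j\cap U$, the functions
$$2^{-\sigma j}(1+\Phi_p/r_j^2)^{-n-m}$$
are bounded in $\mathcal X$, while their transversal derivatives of order $k+1$ at $p$ grow like $2^{(2k+2-\sigma)j}$. Hence each closed symmetric convex set $\{f\in\mathcal X:\|f\|_{C^{k,1}(\overline U)}\le l\}$ has empty interior. Baire's theorem, applied over all integers $l$ and a countable basis of balls, gives the required function $f$. Scale it so that $\||f|^2\|_{\mathcal Y}\le1/(40B^3)$.

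Lemma 2.1 now provides $(u,W)$ with
$$A(u,W)+|u|^2+|W|^2=y_1-|f|^2.$$
The map
$$G=\big(F+\eta u,\ \eta(G^*+W),\ \eta f\big)$$
is CR, of class $C^k$, nowhere $C^{k+1}$, and satisfies $|G|^2=\varphi$. Its number of components is one more than $2n$ times the combined number of components of $H$ and $H'$. This depends only on $n$ and $k$, and is at most $C_n(k\log k)^{n-1}$. ∎

## 6. Proofs of Theorems B and C

**Existence.** A generic linear projection gives a smooth CR embedding $\iota:M\to\mathbb C^{2n}$. Scale it so that $|\iota|<1$, and apply Theorem A to $\varphi=1-|\iota|^2$. Then $(\iota,G)$ is a $C^k$ CR embedding into a sphere.

If $M=\partial\Omega\subset\mathbb C^n$, take $\iota$ to be a small multiple of the identity. By the Bochner–Hartogs theorem, $G$ extends holomorphically to $\Omega$ and is $C^k$ on $\overline\Omega$. By the maximum principle, $(\iota,G)$ embeds $\Omega$ properly into the ball.

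For $\Omega=\mathbb B^n$, this map is nowhere $C^{k+1}$ on the sphere, so it is not rational. Adding zero components gives every larger target dimension. Taking $k$ to be a small multiple of $N^{1/(n-1)}/\log N$ completes the proof of Theorem C.

**The lower bound in Theorem B.** We may assume $k\ge3$. Let $P(z,\bar z,t)$ be a small real polynomial on $\mathbb C^{n-1}\times\mathbb R$ with terms of degrees $3$ through $k$. The set
$$\{\operatorname{Im}w>|z|^2+|w|^2+P(z,\bar z,\operatorname{Re}w)\}$$
has a strictly convex component $\Omega_P$ close to a ball. Near $0$, its boundary is a graph $\operatorname{Im}w=h(z,\bar z,t)$, and $P=h-|z|^2-t^2-h^2$. So $P$ is a smooth function of the $k$-jet of $h$ at $0$.

Suppose $\partial\Omega_P$ has a $C^k$ CR embedding into $S^{2N-1}$. The embedding extends holomorphically to $\Omega_P$, and its Taylor polynomial $\Theta$ of degree $k$ at $0$ is holomorphic. The function $|\Theta|^2-1$ has zero $k$-jet along $\partial\Omega_P$ at $0$. Its normal derivative at $0$ is nonzero, by Hopf's lemma. By the implicit function theorem, the $k$-jet of $h$, and hence $P$, is a smooth function of the coefficients of $\Theta$.

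If every small $P$ arises in this way, Sard's theorem gives
$$2N\binom{k+n}{n}\ge\binom{k+2n-1}{2n-1}-\binom{2n+1}{2}.$$
Therefore $N\ge c_nk^{n-1}$. This lower bound already holds for strictly convex algebraic hypersurfaces. ∎
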